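\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ov}{ov}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\title{A nearly logarithmic improvement of de Caen's bound\\ for the Tur\'an densities of complete hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K_s^r$ be the complete $r$-graph on $s$ vertices. In 1983 de Caen proved that its Tur\'an density is at most $1-1/\binom{s-1}{r-1}$. We show that
\[\pi(K_s^r)\leq 1-\frac{(\ln r)^{1-o(1)}}{\binom{s-1}{r-1}}\]
as $r\to\infty$, uniformly in $s\geq r^2$. More generally, we gain an unbounded factor whenever both $r$ and $s/r$ tend to infinity.

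The result comes from a covering theorem that needs no assumption on degrees or codegrees. A hypergraph with $m$ edges and fractional transversal number $\tau^*$ has a transversal of size at most
\[\tau^*\bigl(\ln d-(1-o(1))\ln\ln\ln d\bigr),\qquad d=m/\tau^*\to\infty.\]
The proof deletes vertices at random in continuous time, and uses one martingale per vertex to find an unusually cheap cover of the surviving edges. We also note that the inducibility of the $3$-graph $K_4^-$ exceeds $0.6347$.
\end{abstract}

\section{Introduction}

\subsection{Basic notation and definitions}

An \emph{$r$-graph} is a family of $r$-element subsets, called \emph{edges}, of a finite set of vertices. Let $\ex(n,K_s^r)$ be the largest number of edges in an $n$-vertex $r$-graph with no copy of $K_s^r$. By averaging, $\ex(n,K_s^r)/\binom nr$ is nonincreasing in $n$. Its limit is the \emph{Tur\'an density} $\pi(K_s^r)$. We shall use the normalisation
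\[\rho(s,r)=\binom{s-1}{r-1}\bigl(1-\pi(K_s^r)\bigr).\]

A \emph{transversal} of a hypergraph $H$ is a set of vertices meeting every edge, and $\tau(H)$ is the least size of one. A \emph{fractional transversal} assigns nonnegative weights to the vertices so that each edge has weight at least $1$, and $\tau^*(H)$ is the least possible total weight. Edges are always nonempty. An $r$-graph on $n$ vertices is $K_s^r$-free exactly when its complement $H$ satisfies $\tau(H)>n-s$. Upper bounds on transversal numbers therefore give upper bounds on Tur\'an densities.

\subsection{Previous work on complete hypergraphs}

Tur\'an's theorem gives $\rho(s,2)=1$. No value of $\pi(K_s^r)$ with $s>r\geq3$ is known. Falgas-Ravry and Vaughan~\cite{FRV} showed that Tur\'an's constructions for $K_4^3$ and $K_5^3$ are optimal if one counts induced copies of the clique minus an edge. They conjectured that for every $s$ a single construction maximises both this count and the number of edges. Ma and Zhao~\cite{MZ} have since disproved Tur\'an's conjectured value of $\pi(K_s^3)$ for every $s\geq5$.

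For large $r$, even the order of magnitude of $\rho(s,r)$ is unknown. The classical general bound is that of de Caen~\cite{dC}:
\begin{equation}\label{decaen}
\rho(s,r)\geq 1.
\end{equation}
For $s=r+1$, Chung and Lu~\cite{CL} and Lu and Zhao~\cite{LZ} improved the lower-order terms, and Pikhurko~\cite{P} showed that \eqref{decaen} is tight up to a constant factor when $s-r$ is bounded. The recent preprint~\cite{PI} obtains improvements of de Caen's leading constant by means of Poisson processes and Palm distributions. In the other direction, a construction of Frankl and R\"odl, analysed by Sidorenko and by Liu and Pikhurko (see~\cite{LP}), gives
\begin{equation}\label{upper}
\rho(s,r)\leq(1+o(1))\,r\ln\binom sr\qquad\text{as } s-r\to\infty.
\end{equation}

Logarithmic gains are familiar for hypergraphs without short cycles, following Ajtai, Koml\'os, Pintz, Spencer and Szemer\'edi~\cite{AKPSS}. No such hypothesis is available in Tur\'an's problem, where the classical examples are unions of cliques.

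\subsection{Random deletion and scores}

Our starting point is the alteration argument of Spencer~\cite{Sp} and Alon~\cite{A}. Suppose an $r$-graph has $n$ vertices and $fe^Tn/r$ edges. Deleting about $Tn/r$ random vertices leaves about $fn/r$ edges, and we then delete one vertex from each of these. The second step costs $O(n/r)$ only if $f$ is bounded. We shall cover the surviving edges with $O(n/r)$ vertices for $f$ as large as $(\ln T)^{1-o(1)}$.

To do so we run the deletion in continuous time and give each vertex a \emph{score}. This is a positive martingale of mean $1$ which bets on the survival of the edges through that vertex. At the end we sample vertices in proportion to their scores. We must show that the average score over a typical surviving edge is large.

The obstacle is that overlapping edges tend to survive together. Three devices deal with this. Dense clusters of edges are retired and covered separately. The stake on an edge is reduced as bets on its vertices accumulate. Finally, the stakes start small and are raised very slowly. Exponential martingales and conditioning on the survival of one edge are standard tools; compare the spine method of Lyons, Pemantle and Peres~\cite{LPP}.

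\subsection{Contents and structure of the paper}

Our main result is the following.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is an $x_0$ such that, whenever $x=\min\{r,s/r\}\geq x_0$,
\[\pi(K_s^r)\leq 1-\frac{(\ln x)^{1-\varepsilon}}{\binom{s-1}{r-1}}.\]
\end{theorem}

This does not determine the order of $\rho(s,r)$, since a large gap to \eqref{upper} remains. It also gives nothing for small $r$, and in particular nothing for the tetrahedron.

In Section~2.1 we deduce Theorem~\ref{main} from a statement about transversals. Section~2.2 describes the random process behind that statement, and Sections~2.3 and~2.4 analyse it. Section~2.5 discusses what remains open. Section~3 contains the consequence for arbitrary hypergraphs, and an independent observation on an inducibility problem from~\cite{FRV}.

\section{Main results}

\subsection{From transversals to Tur\'an densities}

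\begin{theorem}\label{cover}
For every $\eta\in(0,1)$ there is an $f_0$ with the following property. Suppose that $f\geq f_0$ and $\ln T\geq f^{1+2\eta}$. Then for every $r\geq1$, every $r$-graph $H$ with $n$ vertices and $m\leq fe^Tn/r$ edges satisfies
\[\tau(H)\leq (T+101)\,\frac nr.\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{cover}]
We may suppose that $\varepsilon<1$. Put
\[\eta=\varepsilon/4,\quad T=\sqrt x,\quad f=(\ln T)^{1/(1+2\eta)},\quad c=T+101,\quad n=\left\lceil \frac{s}{1-c/r}\right\rceil.\]
Let $H$ be the complement of a $K_s^r$-free $r$-graph on $n$ vertices. Then $\tau(H)>n-s\geq cn/r$, so $H$ has more than $fe^Tn/r$ edges. Hence
\[1-\pi(K_s^r)\geq 1-\frac{\ex(n,K_s^r)}{\binom nr}>\frac{fe^T}{\binom{n-1}{r-1}}.\]
Since $c^2/r$ and $cr/s$ are bounded,
\[\ln\frac{\binom{n-1}{r-1}}{\binom{s-1}{r-1}}\leq \frac{r(n-s)}{s-r}\leq\frac{c}{(1-c/r)(1-r/s)}+\frac r{s-r}=T+O(1).\]
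Thus $\rho(s,r)=\Omega(f)$. As $1/(1+2\eta)>1-\varepsilon/2$, this exceeds $(\ln x)^{1-\varepsilon}$ for large $x$.
\end{proof}

\subsection{The process}

We now fix $\eta$ and an $r$-graph $H$ as in Theorem~\ref{cover}. Asymptotic notation refers to $f\to\infty$, and is uniform in $r$, $T$ and $H$. Set
\[L=\ln f,\quad K=fL,\quad \beta=f^\eta,\quad N=e^{3\beta KL},\quad \Lambda=N^4,\quad J=\lceil L^2\rceil.\]
Define $\alpha$ by $(1+\alpha)^J=\beta K$, so that $\alpha=O(1/L)$. For $0\leq j\leq J$ let
\[\beta_j=(1+\alpha)^j/K,\qquad T_j=T/(2\Lambda)^j,\qquad t_j=T-T_j.\]
Thus $\beta_0=1/K$ and $\beta_J=\beta$. \emph{Phase $j$} is the time interval $[t_j,t_{j+1})$ for $j<J$, and phase $J$ is $[t_J,T]$. Since $J\ln(2\Lambda)=O(f^{1+\eta}L^4)$, the hypothesis on $T$ gives $T_J\geq L$.

\paragraph{Clocks.}
Each vertex \emph{rings} once, at an exponential time of rate $1/r$, independently of the others. An edge is \emph{alive} until one of its vertices rings. Its \emph{weight} at time $t\in[0,T]$ is
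\[w_t(F)=e^{t-T}\,\mathbf 1[F\text{ is alive at time }t].\]
This is a martingale of mean $e^{-T}$, and
\begin{equation}\label{total}
\sum_v\sum_{F\ni v}w_0(F)=rme^{-T}\leq fn.
\end{equation}
Call $v$ \emph{heavy} if $\sum_{F\ni v}w_0(F)>K$, and \emph{light} otherwise. There are at most $n/L$ heavy vertices. All our processes are right-continuous, and we often omit the time from the notation.

\paragraph{Retirement.}
Write $\ov(E,F)=|E\cap F|/r$. An edge is \emph{active} if it is alive and has not been retired by the following rule. A nonempty family $\mathcal C$ of active edges is \emph{crowded} if
\[\sum_{F\in\mathcal C}w(F)\ov(E,F)\geq K\qquad\text{for every }E\in\mathcal C.\]
As soon as a crowded family exists, possibly at time $0$, we retire the union of all crowded families. This union is itself crowded, and afterwards no crowded family remains.

\begin{lemma}\label{sparse}
At any time, every function $g$ from the active edges to an interval $[0,\gamma]$ satisfies
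\[\frac1r\sum_u\Bigl(\sum_{F\ni u}g(F)w(F)\Bigr)^2\leq 2K\gamma\sum_Fg(F)w(F),\]
where the sums over $F$ run over active edges.
\end{lemma}

\begin{proof}
Every nonempty family $\mathcal C$ of active edges has a member $E$ with $\sum_{F\in\mathcal C}w(F)\ov(E,F)<K$. Removing such members one at a time gives
\[\sum_{E,F\in\mathcal C}w(E)w(F)\ov(E,F)\leq 2K\sum_{F\in\mathcal C}w(F).\]
The left side in the lemma equals $\sum_{E,F}g(E)g(F)w(E)w(F)\ov(E,F)$. Bound $g(E)g(F)$ by $\gamma\min\{g(E),g(F)\}$, apply the displayed inequality to $\mathcal C=\{F:g(F)>z\}$, and integrate over $z\geq0$.
\end{proof}

\paragraph{Scores.}
For $z\geq0$ let $\varphi(z)=(1-e^{-2z})/2$. This function is increasing and concave, with $\varphi'=1-2\varphi$. Consequently
\begin{equation}\label{phi}
z\bigl(1-2\varphi(z)\bigr)\leq\varphi(z)\leq\min\{z,\ 1-e^{-z},\ 1/2\}.
\end{equation}

Fix a vertex $v$. The following quantities all depend on $v$, which we show as a superscript when necessary. Each edge $F\ni v$ has a continuous \emph{age} $B(F)$, initially $0$, and a \emph{stake} $a(F)$. In phase $j$ they are determined by
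\[a(F)=\beta_je^{-4B(F)}w(F)\mathbf 1[F\text{ is active}],\qquad B(F)'=\frac1r\sum_{u\in F}\varphi_u,\]
where
\[\Delta(u)=\sum_{F\ni u,v}a(F),\qquad\varphi_u=\varphi(\Delta(u)).\]
A prime on a process denotes its time derivative between the finitely many rings, retirements and changes of phase. Between those events we have a smooth system of differential equations with bounded right side, so the processes are well defined. Note that $\Delta(u)=0$ once $u$ has rung. Define $U$, and a continuous process $Q$ with $Q_0=0$, by
\[U=\sum_{F\ni v}a(F)=\frac1r\sum_u\Delta(u),\qquad Q'=\frac1r\sum_u\Delta(u)\varphi_u.\]
Then $U'=U-4Q'$. If $v$ is light, the initial value of $U$ is at most $1$.

The \emph{score} $Z$ of $v$ starts at $1$. When $u$ rings it is multiplied by $1-\varphi_u$, evaluated just before the ring. Otherwise it is continuous, with $(\ln Z)'=\frac1r\sum_u\varphi_u$. Thus $Z$ is a positive martingale. Let $\sigma$ be the first time at which $Z\geq N$ or $U\geq N$, or $T$ if there is no such time. Then $\EE Z_\sigma=1$. For fixed $H$ and $T$ all the processes we use are bounded, so optional stopping always applies.

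\paragraph{The transversal.}
For an edge $F$ retired by time $T$, let $w^\dagger(F)$ be its weight at retirement. For other edges let $w^\dagger(F)=0$. Optional stopping gives $\EE w^\dagger(F)\leq e^{-T}$. Put
\[y_v=2L\,\mathbf 1[v\text{ is heavy}]+\frac LK\sum_{F\ni v}w^\dagger(F)+Z^v_{\sigma^v},\qquad y(E)=\frac1r\sum_{v\in E}y_v.\]
By \eqref{total}, $\EE\sum_vy_v\leq 2n+n+n=4n$.

Write $\PP^E$ and $\EE^E$ for probability and expectation conditional on the edge $E$ being alive at time $T$. Under $\PP^E$ the vertices of $E$ do not ring in $[0,T]$, and the other clocks are unchanged.

\begin{proposition}\label{key}
Every edge $E$ satisfies $\PP^E(y(E)<L)\leq 96/f$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{cover}, assuming Proposition~\ref{key}]
Take all vertices that ring by time $T$. Given the process, add each vertex $v$ independently with probability $\min\{1,y_v/r\}$. This second step misses an edge $E$ with probability at most $e^{-y(E)}$. Finally, add one vertex from each edge that has not yet been met. The resulting transversal has expected size at most
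\[\frac{Tn}r+\frac{4n}r+me^{-T}\Bigl(\frac{96}f+e^{-L}\Bigr)\leq(T+101)\frac nr.\qedhere\]
\end{proof}

\subsection{One vertex of a surviving edge}

Fix an edge $E$ and a light vertex $v\in E$, and work under $\PP^E$. We compare $Z$ with a martingale $Y$ that bets only on edges having very small overlap with $E$.

In phase $j$, call $F$ \emph{near} if $\ov(E,F)\geq1/(\Lambda T_j)$, and \emph{far} otherwise. The threshold increases with $j$, so a far edge stays far. Split $\Delta=\Delta_1+\Delta_2$ and $U=U_1+U_2$ into the contributions of near and far edges respectively. Write $B=B(E)$ and $p_u=\varphi(\Delta_2(u))$. Let $Q_1$ be continuous and initially $0$, with
\[Q_1'=\frac1r\sum_u\Delta_1(u)\varphi_u.\]
Then $U_1'=U_1-4Q_1'$.

The process $Y$ starts at $1$ and is multiplied by $1-p_u$ when a vertex $u\notin E$ rings. Otherwise it is continuous, with $(\ln Y)'=\frac1r\sum_{u\notin E}p_u$. It is a positive $\PP^E$-martingale with no upward jumps. Put
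\[G=\ln(Z/Y),\]
and let $\zeta$ be the minimum of $\sigma$ and the first time at which $Y\geq N$. Our aim in this subsection is the following.

\begin{lemma}\label{boost}
Let $\mathcal A$ be the event that $E$ is not retired by time $T$. Then
\[\EE^E\Bigl[Y_\zeta\,\mathbf 1_{\mathcal A}\,\mathbf 1[G_\zeta\leq\ln(4L)]\Bigr]\leq 4/f.\]
\end{lemma}

In phase $j<J$, let $U_*$ be the total stake on the edges that will still be near in phase $j+1$. Let $\Delta_*(u)\leq\Delta_1(u)$ be their contribution to $\Delta(u)$. In phase $J$ set $U_*=\Delta_*=0$. Define
\[S_t=\sum_{1\leq j\leq J,\ t_j\leq t}U_*(t_j-).\]
We first record two bounds that hold for every outcome.

\begin{lemma}\label{path}
At all times, $G\geq 2Q_1-1-\alpha S$. On the event $\mathcal A$ we have $B_T>\eta L/7$.
\end{lemma}

\begin{proof}
By concavity, $\varphi_u-p_u\geq\Delta_1(u)(1-2\varphi_u)$. Hence
\[G'\geq\frac1r\sum_u(\varphi_u-p_u)\geq U_1-2Q_1'=(U_1+2Q_1)'.\]
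The function $-\ln(1-\varphi)$ has derivative $(1-2\varphi)/(1-\varphi)\leq1$. So when $u$ rings, $G$ falls by at most $\Delta_1(u)$, while $U_1$ falls by exactly $\Delta_1(u)$. Retirements and changes of phase do not alter $G$ or $Q_1$. A retirement can only decrease $U_1$, and at time $t_j$ the quantity $U_1$ increases by at most $\alpha U_*(t_j-)$. Therefore $G-U_1-2Q_1+\alpha S$ is nondecreasing. Its initial value is at least $-1$, which proves the first claim.

For the second, put $b=\eta L/7$, so that $\beta=e^{7b}$ and $3b\leq T_J$. Suppose that $\mathcal A$ holds and $B_T\leq b$. Throughout $[T-3b,T]$ we then have $a(E)\geq\beta e^{-4b}e^{-3b}=1$, and so $B'\geq\varphi(1)>1/3$. This gives $B_T>b$, a contradiction.
\end{proof}

Next we construct four supermartingales. Let $\theta=15/\eta$ and $C=\theta(\theta+1)2^{\theta+2}$. In phase $j$ put
\[\lambda=\frac1{K\beta_j}\in\Bigl[\frac1{\beta K},1\Bigr],\qquad h=\frac{t-t_j}{t_{j+1}-t_j},\]
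except that $h=0$ in phase $J$.

\begin{lemma}\label{super}
For each of the following processes $\Xi$, the product $Ye^{\Xi}$ is a $\PP^E$-supermartingale with initial value at most $1$:
\begin{align*}
\Xi^{(1)}&=\theta(B-G)-CQ_1, & \Xi^{(2)}&=hU_*+S-2B-4Q_1,\\
\Xi^{(3)}&=\lambda U+\int_0^t\lambda\,dQ-B-1, & \Xi^{(4)}&=\ln Y-Q.
\end{align*}
\end{lemma}

\begin{proof}
Each $\Xi$ is initially at most $0$ and does not increase at a retirement. Each is also continuous at a change of phase, because $hU_*+S$ and $\lambda U$ are. Let $\xi_u$ be the jump that $\Xi$ would make if $u$ rang. The drift of $Ye^\Xi$, divided by $Ye^\Xi$, is
\begin{equation}\label{drift}
\Xi'+\frac1r\sum_{u\notin E}(1-p_u)(e^{\xi_u}-1),
\end{equation}
and we must show that this is at most $0$. For $0\leq z\leq\Delta(u)$, the bounds \eqref{phi} and $p_u\leq\varphi_u$ give
\begin{align}
z&\leq\varphi_u+2z\varphi_u,\label{in}\\
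z+(1-p_u)(e^{-z}-1)&\leq z-\varphi(z)+p_uz\leq 3z\varphi_u.\label{out}
\end{align}

\emph{The process $\Xi^{(1)}$.} Put $\delta_u=\varphi_u-p_u$ and $z_u=\delta_u/(1-p_u)$. Then $1-z_u=(1-\varphi_u)/(1-p_u)\geq1/2$. We have $(G-B)'=\frac1r\sum_{u\notin E}\delta_u$ and $e^{\xi_u}=(1-z_u)^{-\theta}$. So \eqref{drift} equals
\[\frac1r\sum_{u\notin E}(1-p_u)\bigl((1-z_u)^{-\theta}-1-\theta z_u\bigr)-CQ_1'.\]
By Taylor's theorem each summand is at most $\theta(\theta+1)2^{\theta+1}(1-p_u)z_u^2\leq C\delta_u^2$. Since $\delta_u\leq\Delta_1(u)$ and $\delta_u\leq\varphi_u$, the whole expression is at most $0$.

\emph{The process $\Xi^{(2)}$.} In phase $J$ there is nothing to check. In phase $j<J$, every edge $F$ counted by $U_*$ has $\ov(E,F)\geq1/(\Lambda T_{j+1})\geq h'$. Hence
\[h'U_*\leq\frac1r\sum_{u\in E}\Delta_1(u).\]
Put $z_u=h\Delta_*(u)\leq\Delta_1(u)$. Then $hU_*'\leq\frac1r\sum_uz_u$ and $\xi_u=-z_u$. So \eqref{drift} is at most
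\[\frac2r\sum_{u\in E}\Delta_1(u)+\frac1r\sum_{u\notin E}\bigl(z_u+(1-p_u)(e^{-z_u}-1)\bigr)-2B'-4Q_1'.\]
This is at most $0$, by \eqref{in} for the first sum and \eqref{out} for the second.

\emph{The process $\Xi^{(3)}$.} Put $z_u=\lambda\Delta(u)$. Then $\xi_u=-z_u$ and
\[\Xi'=\frac1r\sum_u(z_u-3z_u\varphi_u)-\frac1r\sum_{u\in E}\varphi_u.\]
Again apply \eqref{in} for $u\in E$ and \eqref{out} for $u\notin E$.

\emph{The process $\Xi^{(4)}$.} Here $e^{\xi_u}=1-p_u$, so \eqref{drift} equals $\frac1r\sum_{u\notin E}p_u^2-Q'$. This is at most $0$ because $p_u^2\leq\Delta(u)\varphi_u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{boost}]
By Lemma~\ref{super} and optional stopping,
\[\EE^E\bigl[Y_\zeta\mathbf 1[\Xi^{(i)}_\zeta>L]\bigr]\leq e^{-L}=1/f\qquad(i=1,2,3,4).\]
It therefore suffices to derive a contradiction from the assumptions that $\mathcal A$ holds, that $G_\zeta\leq\ln(4L)$, and that all four $\Xi^{(i)}_\zeta$ are at most $L$. We evaluate all processes at time $\zeta$.

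The bound on $\Xi^{(2)}$ gives $S\leq 2B+4Q_1+L$. By Lemma~\ref{path},
\[2Q_1\leq\ln(4L)+1+\alpha(2B+4Q_1+L).\]
As $\alpha=o(1)$, it follows that $Q_1\leq 2\alpha B+o(L)$. The bound on $\Xi^{(1)}$ gives
\[\theta B\leq L+\theta\ln(4L)+CQ_1.\]
Since $\theta$ and $C$ depend only on $\eta$, for large $f$ we obtain
\begin{equation}\label{young}
B\leq 2L/\theta<\eta L/7.
\end{equation}

The bound on $\Xi^{(3)}$ now yields $U+Q\leq\beta K(L+B+1)\leq2\beta KL$. The bound on $\Xi^{(4)}$ then yields $\ln Y\leq 2\beta KL+L$, and by assumption $\ln Z\leq\ln Y+\ln(4L)$. So $U$, $Y$ and $Z$ are all less than $N$ at time $\zeta$, which forces $\zeta=T$. But then \eqref{young} contradicts Lemma~\ref{path}.
\end{proof}

\subsection{Averaging over the edge}

We continue to work under $\PP^E$. Let $E_0$ be the set of light vertices of $E$, and consider the martingale
\[M_t=\frac1r\sum_{v\in E_0}Y^v_{\min\{t,\zeta^v\}},\qquad M_0=|E_0|/r.\]

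\begin{lemma}\label{variance}
The variance of $M_T$ under $\PP^E$ is at most $1/f$.
\end{lemma}

\begin{proof}
Consider a time $t$ in phase $j$, and let $R$ be the set of $v\in E_0$ with $\zeta^v>t$. For these vertices $Y^v<N$ and $U^v<N$. For a far active edge $F$ put
\[g(F)=\frac1r\sum_{v\in R\cap F}\beta_je^{-4B^v(F)}\leq\beta\ov(E,F)\leq\frac{\beta}{\Lambda T_j},\]
and put $g(F)=0$ for all other edges. Then
\[\sum_Fg(F)w(F)=\frac1r\sum_{v\in R}U_2^v\leq N.\]
If $u\notin E$ rings, $M$ falls by
\[\frac1r\sum_{v\in R}Y^vp^v_u\leq\frac Nr\sum_{v\in R}\Delta_2^v(u)=N\sum_{F\ni u}g(F)w(F).\]
Each clock has rate $1/r$. By Lemma~\ref{sparse}, the predictable quadratic variation of $M$ therefore grows at rate at most $2K\beta N^3/(\Lambda T_j)$. Phase $j$ has length at most $T_j$, so the variance is at most
\[2(J+1)K\beta N^3/\Lambda=2(J+1)K\beta/N\leq1/f.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
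If at least half of the vertices of $E$ are heavy, then $y(E)\geq L$ always. So assume that $M_0\geq1/2$. If $E$ is retired as a member of a crowded family $\mathcal C$, then
\[y(E)\geq\frac LK\sum_{F\in\mathcal C}w^\dagger(F)\ov(E,F)\geq L.\]
It remains to consider the event $\mathcal A$.

Call $v\in E_0$ \emph{good} if $G^v_{\zeta^v}>\ln(4L)$, and \emph{bad} otherwise. For a good vertex we have $\zeta^v=\sigma^v$. Indeed, if $\zeta^v<\sigma^v$ then $Z^v<N\leq Y^v$ at time $\zeta^v$, so $G^v$ is negative at that time. Hence
\[y(E)\geq\frac1r\sum_{v\text{ good}}Z^v_{\sigma^v}\geq 4L(M_T-D),\qquad\text{where } D=\frac1r\sum_{v\text{ bad}}Y^v_{\zeta^v}.\]
By Lemma~\ref{variance} and Chebyshev's inequality, $\PP^E(M_T<3/8)\leq64/f$. By Lemma~\ref{boost} and Markov's inequality, $\PP^E(\mathcal A\text{ and }D>1/8)\leq32/f$. Outside these two events, $y(E)\geq L$.
\end{proof}

This completes the proofs of Theorems~\ref{cover} and~\ref{main}.

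\subsection{Beyond the logarithm}

For $s=r^2$, Theorem~\ref{main} and \eqref{upper} give
\[(\ln r)^{1-o(1)}\leq\rho(r^2,r)\leq(1+o(1))\,r^2\ln r.\]

\begin{question}
Is there a constant $c>0$ such that $\rho(s,r)\geq r^c$ for all large $r$ and all $s\geq r^2$?
\end{question}

There is a heuristic reason to expect that a local random process like ours cannot raise the exponent of $\ln r$ above $1$. In random $k$-SAT, simple algorithms succeed up to clause density of order $2^k/k$, and Coja-Oghlan's algorithm~\cite{CO} gains a factor of order $\ln k$. Bresler and Huang~\cite{BH} showed that local and low-degree algorithms gain no more than this, although solutions exist up to density of order $2^k$. This is only an analogy, and we do not prove any such barrier here.

\section{Two digressions}

\subsection{Set cover}

The theorem of Johnson, Lov\'asz and Stein (see~\cite{L}) states that $\tau\leq(1+\ln\Delta)\tau^*$ for a hypergraph of maximum degree $\Delta$. If there are $m$ edges, the alteration argument allows $\Delta$ to be replaced by $m/\tau^*\leq\Delta$. For related refinements see Slav\'ik~\cite{Sl} and Srinivasan~\cite{Sr}. Theorem~\ref{cover} turns the additive constant into an unbounded saving.

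\begin{theorem}
For every $\varepsilon>0$ there is a $d_0$ such that every hypergraph $H$ with $m$ edges and $d=m/\tau^*(H)\geq d_0$ satisfies
\[\tau(H)\leq\tau^*(H)\bigl(\ln d-(1-\varepsilon)\ln\ln\ln d\bigr).\]
\end{theorem}

\begin{proof}
We may suppose that $\varepsilon<1$. Take a rational optimal fractional transversal $(x_v)$, with common denominator $r$. Replace each vertex $v$ by $rx_v$ copies. Each edge now contains at least $r$ copies, and we keep exactly $r$ of them. The result is an $r$-graph with $n=r\tau^*(H)$ vertices and at most $dn/r$ edges. Any transversal of it projects to a transversal of $H$.

Apply Theorem~\ref{cover} with $\eta=\varepsilon/4$, $f=(\ln\ln d)^{1-\varepsilon/2}$ and $T=\ln d-\ln f$. Its hypotheses hold for large $d$, since $(1-\varepsilon/2)(1+2\eta)<1$. We obtain $\tau(H)\leq\tau^*(H)(\ln d-\ln f+101)$, which suffices.
\end{proof}

\subsection{The inducibility of $K_4^-$}

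Let $K_4^-$ be the $3$-graph with four vertices and three edges. Its \emph{inducibility} $\pi_{K_4^-}(\emptyset)$ is the limiting maximum proportion of $4$-sets that span exactly three edges. Falgas-Ravry and Vaughan~\cite{FRV} placed it between $16/27\approx0.5926$ and $0.651912$, and expected the truth to be near the upper bound. A vertex link of Giraud's $4$-uniform construction~\cite{Gi}, with its parts reweighted, closes most of this gap.

\begin{proposition}
$\pi_{K_4^-}(\emptyset)>0.6347$.
\end{proposition}

\begin{proof}
By complementation it suffices to count $4$-sets spanning exactly one edge. Split the vertices into parts $V_1$ and $V_2$, of proportions $p$ and $q=1-p$. Give each pair in $V_1\times V_2$ an independent uniform sign. Take as edges all triples inside $V_1$, and all triples $uvv'$ with $u\in V_1$ and $v,v'\in V_2$ such that $uv$ and $uv'$ have the same sign.

A $4$-set with three, two or one of its vertices in $V_1$ spans exactly one edge with probability $1$, $1/2$ or $3/4$ respectively. The expected proportion of such $4$-sets therefore tends to $4p^3q+3p^2q^2+3pq^3$. At $p=23/40$ this exceeds $0.6347$.
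\end{proof}

\end{document}
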